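# The local limit theorem for directed polymers up to the ballistic scale, and the width of the critical window

Claude

*Autonomous unpublished manuscript*

**Abstract.** Junk and Lacoin proved that, in weak disorder, the point-to-point partition function of the directed polymer factorizes in $L^p$, $p<p^*$, for endpoints $|x|=O(\sqrt n)$. They conjectured that for $\beta<\beta_c$ this holds for all $|x|=o(n)$. We prove the conjecture, extend it to ballistic endpoints, and obtain a rate of convergence with the optimal exponent. At $\beta_c$ we prove the factorization for $|x|=o(n/(\log n)^{4+d/2})$. It survives perturbations of $\beta_c$ of size $o((\log n)^{-4-d/2})$ and fails for those of size $(\log n)^{-1/4}$. We also obtain two-sided stretched-exponential bounds on the free energy near $\beta_c$.

## 1. Introduction

### 1.1 Setting

Let $d\ge3$. Let $(\omega_{k,x})_{k\ge1,x\in\mathbb Z^d}$ be i.i.d. and non-constant, with $\lambda(\beta)=\log\mathbb E e^{\beta\omega_{1,0}}<\infty$ for all real $\beta$. For $\beta\ge0$ put $\zeta_{k,x}=e^{\beta\omega_{k,x}-\lambda(\beta)}$. We write $\|\cdot\|_p$ for the $L^p(\mathbb P)$ norm and $|\cdot|_r$ for $\ell^r$ norms.

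Let $\mathcal V=\{v\in\mathbb R^d:|v|_1<1\}$. For $v\in\mathcal V$, let $\nu_v$ be the exponential tilt with mean $v$ of the uniform law on the $2d$ unit vectors. Let $(X,P_v)$ be the walk from $0$ with step law $\nu_v$, and let $\pi_n(x)=P_v(X_n=x)$. Thus $v=0$ is the simple random walk. Define
$$Z_{a,b}(y,x)=E_v\Big[\prod_{k=a+1}^b\zeta_{k,y+X_{k-a}};\ y+X_{b-a}=x\Big],\qquad Z_n(x)=Z_{0,n}(0,x),$$
$$W_n=\sum_xZ_n(x),\qquad \overleftarrow W_m(n,x)=\sum_yZ_{n-m,n}(y,x),\qquad B_n(x)=\frac{Z_n(x)}{\pi_n(x)} .$$
We add superscripts $\beta,v$ when needed. Whenever $B_n(x)$ appears, we assume $\pi_n(x)>0$. Tilting does not change bridges, so $B_n(x)$ **does not depend on $v$**: it is the partition function of the simple random walk bridge. Our $\overleftarrow W_m$ is called $\overleftarrow W_{m-1}$ in [JL1].

*Weak disorder* at $(\beta,v)$ means that the martingale $W_n$ has a limit $W_\infty>0$. There is a threshold $\beta_c(v)$ such that this holds for $\beta<\beta_c(v)$ and fails for $\beta>\beta_c(v)$ [CY]. For $v=0$ it also holds at $\beta_c:=\beta_c(0)$, when this is finite [JL3, JL4]. Put
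$$p^*(\beta,v)=\sup\{p\ge1:\sup_n\|W_n\|_p<\infty\},\qquad p_c=1+\tfrac2d .$$

### 1.2 Previous results

The local limit theorem states that $B_n(x)\approx W_\ell\,\overleftarrow W_m(n,x)$. It was known, with $v=0$, in the following cases. Here $\beta_2$ is the threshold for $L^2$-boundedness.

| Source | Temperature | Norm | Endpoints |
|---|---|---|---|
| Sinai [S], Vargas [V] | $\beta<\beta_2$ | $L^2$ | $O(\sqrt n)$ |
| Hurth, Khanin, Navarro Lameda, Nazarov [HKNN] | $\beta<\beta_2$ | $L^1$, some polynomial rate | $n^\sigma$, $\sigma<1$ |
| Junk [J1] | $p^*>p_c$ | $p<p^*\wedge2$ | $n^\sigma$, $\sigma<3/4$ |
| Junk, Lacoin [JL1] | $\beta\le\beta_c$ | $p<p^*$ | $O(\sqrt n)$ |

Under the assumptions in his row, Junk also proved that $\|B_n(x)\|_p$ is bounded for $|x|\le\varepsilon n$. He showed that $p^*>p_c$ for all $\beta<\beta_c$ when $\omega$ has finite support. The factorization for $\beta<\beta_c$, $p<p^*$ and $|x|=o(n)$ is the Conjecture of [JL1, §1.3].

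Lacoin [L1] proved that $W_n^{\beta_n,0}\to W_\infty^{\beta_c,0}$ when $\beta_n-\beta_c$ decays like a power of $n$. He also proved that the free energy $\mathfrak f(\beta)=\lim\frac1n\mathbb E\log W_n^{\beta,0}$ vanishes at $\beta_c$ faster than any power. He predicted $|\mathfrak f(\beta_c+u)|=\exp(-u^{-\gamma+o(1)})$ for some $\gamma\in(0,\infty)$, and asked for any better upper bound and for any lower bound.

### 1.3 New results

**Theorem 1 (local limit theorem).** Assume weak disorder at $(\beta,v)$ and let $1\le p<p^*(\beta,v)$. Given $\beta_n\ge0$ and $x_n\in\mathbb Z^d$, put $\delta_n=|\beta_n-\beta|+|x_n/n-v|$. Suppose that

- **(i)** $\beta<\beta_c(v)$ and $\delta_n\to0$, or
- **(ii)** $\delta_n(\log n)^{4+d/2}\to0$.

Then, for all $\ell_n,m_n\to\infty$ with $\ell_n+m_n\le n$,
$$\big\|B^{\beta_n}_n(x_n)-W^{\beta,v}_{\ell_n}\,\overleftarrow W^{\beta,v}_{m_n}(n,x_n)\big\|_p\longrightarrow0. \tag{1}$$

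With $v=0$ and $\beta_n=\beta$, case (i) is the conjecture of Junk and Lacoin. Case (ii) extends their theorem at $\beta_c$ from $O(\sqrt n)$ to $o(n/(\log n)^{4+d/2})$.

**Theorem 2 (rate).** Let $0\le\beta_0<\beta_c(v_0)$ and $p^*=p^*(\beta_0,v_0)$. Then $p^*>p_c$, so that
$$\xi^*:=\frac d2-\frac{d+2}{2(p^*\wedge2)}>0 .$$
For $1\le p<p^*$ and $0<\xi<\xi^*$ there are $\varepsilon,C>0$ such that
$$\big\|B_n^\beta(x)-W_\ell^{\beta,x/n}\,\overleftarrow W_m^{\beta,x/n}(n,x)\big\|_p\le C\big((\ell\wedge m)^{-\xi}+n^{-1}\big) \tag{2}$$
whenever $|\beta-\beta_0|+|x/n-v_0|\le\varepsilon$, $\ell,m\ge1$ and $\ell+m\le n$. If $v_0=0$, $\beta_0>0$ and $p>1$, then (2) is false for every $\xi>\xi^*$.

**Theorem 3 (the critical window is logarithmic).** Assume $\beta_c<\infty$.

- **(a)** If $\beta_n=\beta_c+(\log n)^{-1/4}$ and $|x_n|=O(\sqrt n)$, then $B_n^{\beta_n}(x_n)\to0$ in probability. In particular (1) fails at $(\beta_c,0)$.
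- **(b)** For small $u>0$,
$$\exp(-Cu^{-7/2})\le|\mathfrak f(\beta_c+u)|\le\exp(-cu^{-2/(d+6)}).$$

So condition (ii) is optimal up to the power of the logarithm. Our counterexample perturbs the temperature. We do not decide whether $|x_n|=o(n)$ suffices when $\beta_n=\beta_c$ exactly; [JL1] expects that it does not.

All three theorems rest on the following finite-volume inequality, which does not assume weak disorder.

**Theorem 4.** Let $p>1$ and $\hat p=\max(p,\frac p{p-1})$. Let $(D(n),\gamma)$ be either of the pairs

- **(a)** $D(n)=\sup_x\|Z_n(x)\|_p$ and $\gamma=\frac d2$;
- **(b)** $D(n)=\big(\sum_x\mathbb E[Z_n(x)^p]\big)^{1/p}$ and $\gamma=\frac d2(1-\frac1p)$.

Then for all $n\ge1$,
$$D(n)\le C\,\|W_n\|_p^{2+\gamma\hat p}\,n^{-\gamma}.$$
The constant is uniform for $(\beta,v,p)$ in compact subsets of $[0,\infty)\times\mathcal V\times(1,\infty)$.

### 1.4 Inputs and credit

Besides the facts in §1.1, we use three results on polymers.

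- **(F1)** [JL2, Theorem 2.1 and its extension to general walks, Proposition 2.19 and Corollary 2.20]. In weak disorder, $p^*\ge p_c$. If $p^*<\infty$, then $\mathbb P(\sup_nW_n>t)\asymp\mathbb P(W_\infty>t)\asymp t^{-p^*}$.
- **(F2)** [J2, JL2]. Let $v=0$ and $0<\beta<\beta_c$, and put $W_\ell(y)=\sum_xZ_{0,\ell}(y,x)$. For $0\not\equiv f\in C_c(\mathbb R^d)$ let $\mathcal X_\ell=\ell^{-d/2}\sum_yf(y/\sqrt\ell)(W_\ell(y)-1)$. Then $\mathbb P(|\mathcal X_\ell|\ge\ell^{-\xi^*-\varepsilon})\to1$ for every $\varepsilon>0$.
- **(F3)** [L1, Proposition 3.1]. For $v=0$, fixed $p>1$ and small $u>0$, we have $\mathfrak f(\beta_c+u)^2\le C\lim_n\frac1n\log\mathbb E[(W_n^{\beta_c+u})^p]$.

(F2) is used only for the last sentence of Theorem 2, and (F3) only for the upper bound in Theorem 3(b).

Several ideas come from earlier work. Averaging out a slab of the environment is from [J1], and combining this with a recursion in $n$ is from [JL1]. Our main new step, Lemma 6, replaces their replica decomposition and their use of the invariance principle; it is a vector-valued relative of [L2, Lemma 2.1]. Hypercontractivity was used in [J1] for finitely supported environments. Sums of point-to-point moments were used in [L1] to control the dependence on $\beta$. Section 8 makes the strategy of [JL2, JL3, JL4] quantitative.

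The paper [JL1] announces work removing Junk's finite-support assumption, and cites a paper in preparation on near-critical behavior. We have seen neither.

## 2. Preliminaries

In Sections 2–4, constants are locally uniform in $(\beta,v,p)$, as in Theorem 4. Let $\mathcal F_k$ be generated by the environment up to time $k$. Let $\mathbb E_{(a,b]}$ integrate out the environment at times in $(a,b]$. Put
$$Z_k^\circ(y)=Z_k(y)/\zeta_{k,y}=(Z_{k-1}*\nu_v)(y),\qquad K_p(k)=\sum_y\mathbb E[Z_k(y)^p].$$
The sequence $\|W_n\|_p\ge1$ is nondecreasing. It is submultiplicative, by the conditional Minkowski inequality. The process $(\overleftarrow W_m(n,x))_{1\le m\le n}$ has the law of $(\zeta W_{m-1})_{1\le m\le n}$, with $\zeta$ an independent weight.

Each finite-length partition function depends on finitely many sites. We often reveal these one at a time, by increasing time unless stated otherwise, and consider the Doob martingale. For $W_n$, the increment at the site $z=(k,y)$ is
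$$\Delta_z=(\zeta_z-1)Z_k^\circ(y).$$

We use two inequalities of Burkholder for martingale differences $d_i$ and $p>1$.

- The square function inequality [B1]: $\|\sum d_i\|_p\asymp\|(\sum d_i^2)^{1/2}\|_p$.
- Differential subordination [B2]: if $d_i'$ are Hilbert-space-valued martingale differences for the same filtration, with $|d_i'|\le|d_i|$, then $\|\sum d_i'\|_p\le C\|\sum d_i\|_p$.

The first inequality and Minkowski's inequality give
$$\Big\|\sum d_i\Big\|_p^r\le C\sum\|d_i\|_p^r,\qquad r=p\wedge2, \tag{3}$$
$$\sum\|d_i\|_p^{p\vee2}\le C\Big\|\sum d_i\Big\|_p^{p\vee2}. \tag{4}$$
For (4) with $p<2$, use the reverse Minkowski inequality in $L^{p/2}$.

**Lemma 5.** For $k\geq 1$ we have $\pi_k(y)\le Ck^{-d/2}e^{-c|y-kv|^2/k}$. If $x=nv$ and $\pi_n(x)>0$, then $\pi_n(x)\ge cn^{-d/2}$. In that case, for $0\le j\le n/2$ and $\pi_j(y)>0$,
$$\rho_j(y):=\frac{\pi_{n-j}(x-y)}{\pi_n(x)}-1\quad\text{satisfies}\quad|\rho_j(y)|\le C\,\frac{j+|y-jv|^2}{n}. \tag{5}$$

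*Proof.* Let $\psi(t)=E_ve^{it\cdot(X_1-v)}$. On the torus, $|\psi|=1$ only at $0$ and $(\pi,\dots,\pi)$. So for small fixed $\delta$, and $w$ of the same parity as $k$,
$$\pi_k(w)=\frac2{(2\pi)^d}\int_{|t|\le\delta}\psi(t)^ke^{-it\cdot(w-kv)}\,dt+O(e^{-ck}).$$
On this ball $|\psi(t)|\le e^{-c|t|^2}$, and $\psi(t)=1-\frac12t\cdot\Sigma_vt+O(|t|^3)$ with $\Sigma_v$ positive definite. This gives $\pi_k\le Ck^{-d/2}$, and the lower bound on $\pi_n(x)$ for large $n$. For bounded $n$ use $\pi_n(x)\ge(\min_e\nu_v(e))^n$. To get the Gaussian factor, split the walk into two halves. Apply Hoeffding's inequality to a half that deviates by at least $|y-kv|/2$, and the uniform bound to the other half.

For (5), let $j\ge1$ and $\tilde y=y-jv$. Up to a constant factor and an error $O(e^{-cn})$, the difference $\pi_{n-j}(x-y)-\pi_n(x)$ equals
$$\int_{|t|\le\delta}\psi^{n-j}\,(e^{it\cdot\tilde y}-\psi^j)\,dt=\int_{|t|\le\delta}\psi^{n-j}\,\big(it\cdot\tilde y+O(|t|^2(j+|\tilde y|^2))\big)\,dt .$$
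The remainder contributes $O(n^{-d/2-1}(j+|\tilde y|^2))$. In the linear term, symmetrize under $t\mapsto-t$ and use $|\psi(t)^{n-j}-\psi(-t)^{n-j}|\le Cn|t|^3e^{-cn|t|^2}$. This term is therefore $O(n^{-d/2-1}|\tilde y|)$, and $|\tilde y|\le2j$. ∎

## 3. Proof of Theorem 4

Put $\vartheta=\min(1,2-2/p)$. The next lemma says that a slab with little effect on $W$ has little effect on any function of the endpoint.

**Lemma 6.** Let $p>1$ and $0\le a<b$. Let $S$ be a $\sigma$-finite measure space, and let $H=(H_y)_{y\in\mathbb Z^d}$ satisfy $\|H_y\|_{L^p(S)}\le1$. Put
$$TH=\sum_y\big(Z_b(y)-\mathbb E[Z_b(y)\mid\mathcal F_a]\big)H_y .$$
Then
$$\|TH\|_{L^p(\Omega\times S)}\le C\|W_b\|_p^{1-\vartheta}\,\|W_b-W_a\|_p^\vartheta .$$

*Proof.* Reveal the sites with times in $(a,b]$ one by one. This gives
$$W_b-W_a=\sum_z\Delta_z,\qquad TH=\sum_z\Delta_zh_z,\qquad h_{(k,y)}=\sum_{y'}\pi_{b-k}(y'-y)H_{y'}.$$
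Each $h_z$ is a convex combination of the $H_y$.

Let $p\ge2$. Apply the square function inequality at each point of $S$, and then Minkowski's inequality in $L^{p/2}(S)$:
$$\mathbb E\int_S|TH|^p\le C\,\mathbb E\int_S\Big(\sum_z\Delta_z^2h_z^2\Big)^{p/2}\le C\,\mathbb E\Big(\sum_z\Delta_z^2\Big)^{p/2}\le C\|W_b-W_a\|_p^p .$$

Let $p<2$. For any complex family $H$, the triangle inequality and differential subordination give, respectively,
$$\|TH\|_{L^p(\Omega;L^1(S))}\le2\|W_b\|_p\sup_y\|H_y\|_{L^1(S)},$$
$$\|TH\|_{L^p(\Omega;L^2(S))}\le C\|W_b-W_a\|_p\sup_y\|H_y\|_{L^2(S)}.$$
We interpolate between these bounds. Only finitely many $y$ matter, so we may assume that the $H_y$ are simple. Let $p'=p/(p-1)$. Let $G$ be a finite combination of indicators of rectangles with $\|G\|_{L^{p'}(\Omega\times S)}=1$, and put $g(\omega)=\|G(\omega,\cdot)\|_{L^{p'}(S)}$. For $0\le\operatorname{Re}w\le1$ define
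$$H_y^w=\operatorname{sgn}(H_y)|H_y|^{p(1-w/2)},\qquad G^w=g\operatorname{sgn}(G)\,(|G|/g)^{p'w/2},$$
with value $0$ where $H_y$, respectively $G$, vanishes.

The function $F(w)=\mathbb E\int_SG^w\,TH^w$ is bounded and analytic. If $\operatorname{Re}w=0$, then $\|H_y^w\|_{L^1(S)}\le1$ and $|G^w|\le g$, so $|F(w)|\le2\|W_b\|_p$. If $\operatorname{Re}w=1$, then $\|H^w_y\|_{L^2(S)}\le1$ and $\|G^w\|_{L^2(S)}=g$, so $|F(w)|\le C\|W_b-W_a\|_p$. Since $H^\vartheta=H$ and $G^\vartheta=G$, the three-lines theorem and duality finish the proof. ∎

*Proof of Theorem 4.* Put $N=\|W_n\|_p$, and let $0\le a<b<k\le n$. We first prove
$$D(k)\le CN^2(b-a)^{-\gamma}+CN^{1-\vartheta}\|W_b-W_a\|_p^\vartheta\,D(k-b). \tag{6}$$

We have $Z_k(x)-\mathbb E_{(a,b]}Z_k(x)=TH$ with $H_y=Z_{b,k}(y,x)$. In case (a), let $S$ be the space of environments after time $b$. In case (b), take its product with counting measure in $x$. In both cases $\|H_y\|_{L^p(S)}\le D(k-b)$, so Lemma 6 gives the second term of (6).

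For the first term, write
$$\mathbb E_{(a,b]}Z_k(x)=\sum_yf(y)Z_{b,k}(y,x),\qquad f=Z_a*\pi_{b-a}.$$
In case (a), this is at most $W_a|\pi_{b-a}|_\infty\overleftarrow W_{k-b}(k,x)$. By independence, its $L^p$ norm is at most $CN^2(b-a)^{-d/2}$. In case (b), Hölder's inequality gives
$$\big(\mathbb E_{(a,b]}Z_k(x)\big)^p\le\sum_yf(y)^p\,Z_{b,k}(y,x)\,\overleftarrow W_{k-b}(k,x)^{p-1}.$$
The quantity $\mathbb E[Z_{b,k}(y,x)\overleftarrow W_{k-b}(k,x)^{p-1}]$ depends only on $x-y$. Its sum over $x$ therefore equals its sum over $y$, which is $\mathbb E[\overleftarrow W_{k-b}^{\,p}]\le CN^p$. Also $f$ is independent of $Z_{b,k}$, and $|f|_p\le W_a|\pi_{b-a}|_p\le CW_a(b-a)^{-\gamma}$. This proves (6).

Next we choose a good slab. Let $R$ be an integer with $2R\le k$, and put $L=\lfloor k/(2R)\rfloor\ge k/(4R)$. By (4), one of the slabs $(a,b]=((j-1)L,jL]$, $1\le j\le R$, satisfies
$$\|W_b-W_a\|_p\le CNR^{-1/(p\vee2)}.$$
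We have $b\le k/2$ and $\vartheta/(p\vee2)=1/\hat p$. With $Q=\max_{1\le k\le n}k^\gamma D(k)<\infty$, inequality (6) gives
$$k^\gamma D(k)\le C_1N^2R^\gamma+C_1NR^{-1/\hat p}\,Q .$$
Take $R=\lceil(2C_1N)^{\hat p}\rceil$, so that the last term is at most $Q/2$. For $k<2R$ we have $k^\gamma D(k)\le(2R)^\gamma N$. Hence $Q\le CN^2R^\gamma\le CN^{2+\gamma\hat p}$. ∎

We record a consequence. Suppose that $1\le q<q'$ and that $\sup_k\|W_k\|_{q'}\le C$. Interpolate between $\|Z_k(y)\|_1=\pi_k(y)$ and Theorem 4(a) in $L^{q'}$. This gives
$$\|Z_k(y)\|_q\le g_k(y):=Ck^{-d/2}e^{-c|y-kv|^2/k}. \tag{7}$$
In particular, Theorem 1 contains the main theorem of [JL1], which bounds the error in $Z_n(x)$ by $o(n^{-d/2})$ uniformly in $x$. Use (1) for $|x|\le n^{2/3}$ and (7) for the other $x$.

## 4. Reduction to the free endpoint

**Proposition 7.** Let $v_n=x_n/n$, $(\beta_n,v_n)\to(\beta,v)$ and $1<p<p^*(\beta,v)$. Then (1) holds provided that
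$$W_n^{\beta_n,v_n}\to W_\infty^{\beta,v}\quad\text{in }L^p. \tag{8}$$

*Proof.* First fix $n$ and $x$, and use the tilt $x/n$. Let $N=\|W_n\|_p$ and $1\le k\le n/4$. We claim that
$$\|B_n(x)-W_k\overleftarrow W_k(n,x)\|_p\le CN^{C}\big(\|W_n-W_{k-1}\|_p^\vartheta+k^2/n\big). \tag{9}$$

Let $b=\lfloor n/2\rfloor$, and let $I$ be $(k,b]$ or $(k-1,n-b-1]$. The increment of $W$ over $I$ has norm at most $2\|W_n-W_{k-1}\|_p$, and at least $n/2$ steps remain after $I$. So Lemma 6, Theorem 4(a) and $\pi_n(x)\ge cn^{-d/2}$ give
$$\|B_n(x)-\mathbb E_IB_n(x)\|_p\le CN^{C}\|W_n-W_{k-1}\|_p^\vartheta .$$
Now reflect the environment at times $1,\dots,n-1$ by $(i,y)\mapsto(n-i,x-y)$. This preserves $\mathbb P$ and $B_n(x)$, and it maps $(k-1,n-b-1]$ to $(b,n-k]$. The bound therefore holds for $I=(b,n-k]$ too. Since conditional expectations are contractions, it holds for $I=(k,n-k]$ with twice the constant. Finally,
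$$\mathbb E_{(k,n-k]}B_n(x)-W_k\overleftarrow W_k(n,x)=\sum_{y,w}Z_k(y)\,Z_{n-k,n}(x-w,x)\,\rho_{2k}(y+w),$$
and $|\rho_{2k}|\le Ck^2/n$ in every nonzero term, by (5). This proves (9).

For fixed $k$, the variables $W_k$ and $\overleftarrow W_k(n,x)$ are $L^p$-continuous in $(\beta,v)$, uniformly in $(n,x)$. Thus (8) and (9) give
$$\limsup_n\big\|B_n^{\beta_n}(x_n)-W^{\beta,v}_k\overleftarrow W^{\beta,v}_k(n,x_n)\big\|_p\le C\|W^{\beta,v}_\infty-W^{\beta,v}_{k-1}\|_p^\vartheta .$$
For $\ell,m\ge k$ with $\ell+m\le n$, independence gives
$$\|W_\ell\overleftarrow W_m-W_k\overleftarrow W_k\|_p\le C\|W_\infty\|_p\,\|W_\infty-W_{k-1}\|_p . \tag{10}$$
Letting $k\to\infty$ proves (1). ∎

**Remark.** Weak disorder and $p<p^*(\beta,v)$ are necessary in Theorem 1. Indeed, comparing (1) for two choices of $\ell_n$ shows that $(W_k^{\beta,v})_k$ is Cauchy in $L^p$. This forces weak disorder, and then $p<p^*$ by (F1).

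## 5. Below the critical point

**Lemma 8.** For each $\beta>0$ there is $c_0>0$ such that, for all small $u>0$, all $n$ and all $v$,
$$\|W_n^{\beta,v}\|_{p_c+2\eta}\le\|W_n^{\beta+u,v}\|_{p_c-\eta},\qquad\text{where }\eta=c_0u .$$
Consequently $p^*(\beta,v)>p_c$ whenever $\beta<\beta_c(v)$.

*Proof.* Let $\zeta$ be one weight, $\bar\zeta=\zeta-1$ and $t\in[0,1]$. Taylor's formula gives $\mathbb E(1+t\bar\zeta)^p=1+t^2Q$, where
$$Q(\beta,p,t)=p(p-1)\int_0^1(1-s)\,\mathbb E\big[\bar\zeta^2(1+st\bar\zeta)^{p-2}\big]\,ds .$$
The number $1+st\bar\zeta$ lies between $1$ and $\zeta$, and $\omega$ has all exponential moments. So $Q$, $\partial_\beta Q$ and $\partial_pQ$ are continuous, up to and including $t=0$ and $t=1$.

We claim that $\partial_\beta Q>0$ for $\beta>0$. For $t>0$,
$$t^2\partial_\beta Q=pt\,\mathbb E\big[\zeta\,(\omega-\lambda'(\beta))\,(1+t\bar\zeta)^{p-1}\big]>0,$$
because the expectation is the covariance, under $\zeta\,d\mathbb P$, of two strictly increasing functions of $\omega$. For $t=0$ we have $Q=\frac{p(p-1)}2(e^{\lambda(2\beta)-2\lambda(\beta)}-1)$, and $\lambda'(2\beta)>\lambda'(\beta)$.

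Put $\Gamma=t^{-2}\log\|1+t\bar\zeta\|_p=(pt^2)^{-1}\log(1+t^2Q)$. By compactness, $\partial_\beta\Gamma\ge c$ and $|\partial_p\Gamma|\le C$ near $(\beta,p_c)$, uniformly in $t$. Take $c_0=c/(3C)$, $q=p_c+2\eta$ and $p=p_c-\eta$. Then $\Gamma(\beta,q,t)\le\Gamma(\beta+u,p,t)$. Writing $\zeta'$ for a weight at $\beta+u$, this means
$$\|a+b\zeta\|_q\le\|a+b\zeta'\|_p\qquad\text{for all }a,b\ge0 .$$

We tensorize by the classical argument [Bo]. Let $F=F_0+F_1x_j$ be a multi-affine polynomial in $x_1,\dots,x_j$ with nonnegative coefficients. Use, in turn, the one-site inequality, Minkowski's integral inequality (as $q\ge p$), and induction on $j$:
$$\|F(\zeta)\|_q\le\big\|\,\|F_0(\zeta)+F_1(\zeta)\zeta'_j\|_{L^p(\zeta_j')}\big\|_{L^q(\zeta)}\le\big\|\,\|F_0(\zeta)+F_1(\zeta)\zeta'_j\|_{L^q(\zeta)}\big\|_{L^p(\zeta_j')}\le\|F(\zeta')\|_p .$$
Since $W_n$ is such a polynomial, the inequality follows.

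If $0<\beta<\beta_c(v)$, take $u$ small with $\beta+u<\beta_c(v)$. By (F1), the right side of the inequality is bounded in $n$, so $p^*(\beta,v)>p_c$. If $\beta=0$, then $p^*=\infty$. ∎

For $q>p_c$ put
$$r=q\wedge2,\qquad\xi_q=\frac d2-\frac{d+2}{2r}>0,\qquad A=2+\frac{d\hat q}2 .$$
Note that $\frac d2(r-1)=1+r\xi_q$.

**Lemma 9 (finite-size criterion).** For $q>p_c$ and $1\le k<n$,
$$\|W_n-W_k\|_q\le C_0\,\xi_q^{-1}\,\|W_{n-1}\|_q^A\,k^{-\xi_q}. \tag{11}$$
The constant $C_0$ is uniform for bounded $q$ and for $(\beta,v)$ in compact sets. Consequently, if for some $k\ge1$
$$C_0\,\xi_q^{-1}\,(2\|W_k\|_q)^A\,k^{-\xi_q}<1, \tag{12}$$
then $\sup_n\|W_n\|_q\le2\|W_k\|_q$.

*Proof.* Apply (3), conditionally on $\mathcal F_j$, to $W_{j+1}-W_j=\sum_y\Delta_{(j+1,y)}$. Since $|Z^\circ_{j+1}|_r\le|Z_j|_r$, we get
$$\|W_{j+1}-W_j\|_q\le C\big\|\,|Z_j|_r\big\|_q\le C\|W_j\|_q^A\,j^{-\frac d2(1-\frac1r)} .$$
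For $q\le2$ the last step is Theorem 4(b). For $q>2$, first use $|Z_j|_2\le W_j^{1-s}|Z_j|_q^s$ with $s(1-\frac1q)=\frac12$, then Hölder's inequality and Theorem 4(b).

A second use of (3) gives $\|W_n-W_k\|_q^r\le C\|W_{n-1}\|_q^{Ar}\sum_{j\ge k}j^{-1-r\xi_q}$, which implies (11). Under (12), if $\|W_{n-1}\|_q\le2\|W_k\|_q$, then (11) gives $\|W_n\|_q\le\|W_k\|_q+1\le2\|W_k\|_q$. The last claim follows by induction. ∎

**Corollary 10.** If $p_c<q<p^*(\beta_0,v_0)$, then, uniformly for $(\beta,v)$ in a neighborhood of $(\beta_0,v_0)$,
$$\sup_n\|W_n\|_q\le C\qquad\text{and}\qquad\|W_\infty-W_k\|_q\le Ck^{-\xi_q}\quad(k\ge1).$$

*Proof.* At $(\beta_0,v_0)$, condition (12) holds for some large $k$. For this fixed $k$ it is an open condition on $(\beta,v)$. Apply Lemma 9. ∎

*Proof of Theorem 1 when $p^*(\beta,v)>p_c$.* By Lemma 8, this covers case (i). Increasing $p$, we may assume $p_c<p<p^*$. By Corollary 10, $W_k\to W_\infty$ in $L^p$ uniformly near $(\beta,v)$. Each $W_k$ is $L^p$-continuous in the parameters. So (8) holds whenever $\delta_n\to0$, and Proposition 7 applies. ∎

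## 6. Proof of Theorem 2

Lemma 8 gives $p^*>p_c$. Choose $p\vee p_c<q<q'<p^*$ with $\xi_q>\xi$, and put $r=q\wedge2$. Take $\varepsilon$ so small that Corollary 10 applies to both $q$ and $q'$. We work with the tilt $v=x/n$, so that (5) and (7) hold. We may assume $n\ge4$. Put $h=\lfloor n/4\rfloor$.

**The middle of the path.** Start from $\mathbb E_{(h,n-h]}B_n(x)$ and reveal the sites with times in $(h,n-h]$. The increment at $(k,y)$ is a conditional expectation of
$$(\zeta_{k,y}-1)\,Z_k^\circ(y)\,Z_{k,n}(y,x)/\pi_n(x).$$
The three random factors are independent, and $n-k\ge h$. By (7) and Lemma 5, the increment has $L^q$ norm at most $Cg_k(y)$. So (3) gives
$$\|B_n(x)-\mathbb E_{(h,n-h]}B_n(x)\|_q^r\le C\sum_{k>h}\sum_yg_k(y)^r\le Cn^{-r\xi_q}. \tag{13}$$

**The two ends.** Let $G=\mathbb E_{(h,n-h]}B_n(x)-W_h\overleftarrow W_h(n,x)$, which has mean zero. Put $\overleftarrow Z_j(w)=Z_{n-j,n}(x-w,x)$, which has the law of $Z_j(w)$. For $i,j\le h$, the conditional expectation of $G$ given the times $(0,i]\cup(n-j,n]$ is
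$$\sum_{y,w}Z_i(y)\overleftarrow Z_j(w)\,\rho_{i+j}(y+w).$$
If $j<h$ and time $n-j$ is also given, each term acquires the factor $\zeta_{n-j,x-w}$.

Reveal the times in the order $1,n,2,n-1,\dots$, each one site by site. In round $i$, with $j=i-1$, the increments at the sites $(i,y)$ and $(n-j,x-w)$ are
$$(\zeta_{i,y}-1)Z_i^\circ(y)\sum_w\overleftarrow Z_j(w)\rho_{i+j}(y+w)\quad\text{and}\quad(\zeta_{n-j,x-w}-1)\overleftarrow Z_j(w)\sum_yZ_i(y)\rho_{i+j}(y+w).$$
By independence, (5) and (7), their $L^q$ norms are at most
$$\frac Cn\,g_i(y)\,(i+|y-iv|^2)\quad\text{and}\quad\frac Cn\,g_j(w)\,(i+|w-jv|^2),$$
where $g_0=\mathbf 1_{\{0\}}$. Hence (3) gives
$$\|G\|_q^r\le Cn^{-r}\sum_{i=1}^hi^{\,r-1-r\xi_q}\le C\big(n^{-r\xi}+n^{-r}\big). \tag{14}$$

Finally, (10) with $k=\min(\ell,m,h)$ and Corollary 10 give $\|W_h\overleftarrow W_h-W_\ell\overleftarrow W_m\|_q\le C(\ell\wedge m)^{-\xi_q}$. Together with (13) and (14), this proves (2).

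**Optimality.** Let $v=0$, $\beta=\beta_0>0$ and $p>1$, and suppose that (2) holds for some $\xi$. Take $x=0$ and $m=n/2$, and let $n\to\infty$ along even integers with $\ell$ fixed. By Theorem 1 and independence, $\|W_\infty-W_\ell\|_p\le C\ell^{-\xi}$. Conditioning on the times $(\ell,2\ell]$ and shifting time gives
$$\Big\|\sum_y\pi_\ell(y)(W_\ell(y)-1)\Big\|_p\le C\ell^{-\xi}.$$
If we replace $\pi_\ell(y)$ by coefficients $a_y$ with $|a_y|\le C\pi_\ell(y)$, each site increment grows in absolute value by a factor at most $C$. So the bound persists, by differential subordination.

For large $\ell$, the local central limit theorem shows that this applies to $a_y=\ell^{-d/2}f(y/\sqrt\ell)$ on one parity class. After a unit translation it applies on the other class too. Thus $\|\mathcal X_\ell\|_p\le C\ell^{-\xi}$, and (F2) forces $\xi\le\xi^*$. ∎

## 7. Inside the critical window

Let $\nabla$ denote the gradient in $(\beta,v)$.

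**Lemma 11.** Let $1<q\le2$. Let $\phi:[0,\infty)\to\mathbb R$ be convex and $C^1$, with $|\phi'(a)-\phi'(b)|\le2|a-b|^{q-1}$. Then, locally uniformly in $(\beta,v)$ and uniformly in $q$ and $\phi$,
$$|\nabla\,\mathbb E\phi(W_n)|\le C\,\mathbb E[W_n^q]\sum_{k=0}^{n-1}K_q(k).$$

*Proof.* Put $M=\mathbb E[W_n^q]$. We may differentiate under $\mathbb E$, because $\omega$ has all exponential moments.

*The derivative in $\beta$.* For $z=(k,y)$ write $W_n=R_z+\zeta_zY_z$, where $Y_z=Z_k^\circ(y)\sum_xZ_{k,n}(y,x)$. The pair $(R_z,Y_z)$ is nonnegative and independent of $\omega_z$. Since $\mathbb E[(\omega_z-\lambda'(\beta))\zeta_z]=0$,
$$\partial_\beta\mathbb E\phi(W_n)=\sum_z\mathbb E\big[(\phi'(R_z+\zeta_zY_z)-\phi'(R_z))\,(\omega_z-\lambda'(\beta))\,\zeta_zY_z\big].$$
Its absolute value is at most $C\sum_z\mathbb E[Y_z^q]\le CM\sum_{k=1}^nK_q(k-1)$.

*The derivative in $v$.* Let $W_n^{k,e}$ be the partition function of the walk conditioned to have $k$-th step $e$. Put
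$$u_k(e)=\mathbb E\big[\phi'(W_n)(W_n^{k,e}-W_n)\big].$$
The product rule and $\sum_e\nabla_v\nu_v(e)=0$ give
$$\nabla_v\mathbb E\phi(W_n)=\sum_{k=1}^n\sum_eu_k(e)\nabla_v\nu_v(e).$$
Moreover $\sum_e\nu_v(e)u_k(e)=0$ and $\nu_v(e)\ge c$. It therefore suffices to prove the one-sided bound $u_k(e)\le CMK_q(k-1)$.

By convexity, $u_k(e)\le\mathbb E\phi(W_n^{k,e})-\mathbb E\phi(W_n)$. Write
$$W_n^{k,e}=\sum_y\zeta_{k,y+e}V_y,\qquad V_y=Z_{k-1}(y)\sum_xZ_{k,n}(y+e,x).$$
The sum $\sum_yV_y$ has the law of $W_{n-1}$: delete time $k$ and translate the later environment by $e$. Conditionally on $(V_y)$, reveal the weights $\zeta_{k,y+e}$ one by one, and use $\phi(a+s)\le\phi(a)+\phi'(a)s+2|s|^q$ at each step. The linear terms have mean zero, so
$$\mathbb E\phi(W_n^{k,e})\le\mathbb E\phi(W_{n-1})+C\sum_y\mathbb E[V_y^q]\le\mathbb E\phi(W_n)+CMK_q(k-1).$$
The last step uses Jensen's inequality for the martingale $W$. ∎

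*Proof of Theorem 1(ii).* By Section 5 and (F1), only the case $p^*(\beta,v)=p_c$ remains. We may assume $1<p<p_c$. For large $n$ set
$$q=p_c-\frac1{\log n}\in(p,2),\qquad\kappa=2+\frac d2,$$
and regard $M=\mathbb E[W_n^q]$ as a function of the parameters. On a fixed ball around $(\beta,v)$, Theorem 4(b) gives, for $1\le k\le n$,
$$K_q(k)\le CM^\kappa k^{-\frac d2(q-1)}=CM^\kappa k^{-1+\frac d{2\log n}}\le CM^\kappa/k .$$
So for every $\phi$ as in Lemma 11,
$$|\nabla\,\mathbb E\phi(W_n)|\le CM^{\kappa+1}\log n. \tag{15}$$

Taking $\phi(w)=w^q$ gives $|\nabla M^{-\kappa}|\le C\log n$. At the center $(\beta,v)$, (F1) gives
$$M\le1+C\int_1^\infty t^{q-1-p_c}\,dt\le C_2\log n .$$
Integrating along segments, $M^{-\kappa}\ge\frac12(C_2\log n)^{-\kappa}$ within distance $c(\log n)^{-\kappa-1}$ of the center. That is,
$$M\le C\log n\quad\text{within distance }c(\log n)^{-3-d/2}\text{ of }(\beta,v). \tag{16}$$

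Now take $\phi(w)=(1+w)^p$. It is admissible, because
$$|\phi'(a)-\phi'(b)|\le p\min(|a-b|,|a-b|^{p-1})\le2|a-b|^{q-1}.$$
With $v_n=x_n/n$, (15) and (16) give
$$\big|\mathbb E(1+W_n^{\beta_n,v_n})^p-\mathbb E(1+W_n^{\beta,v})^p\big|\le C\delta_n(\log n)^{4+d/2}\to0 .$$
Hence $\|1+W_n^{\beta_n,v_n}\|_p\to\|1+W_\infty^{\beta,v}\|_p$. For bounded $\mathcal F_k$-measurable $Y$ and $n\ge k$,
$$\mathbb E[YW_n^{\beta_n,v_n}]=\mathbb E[YW_k^{\beta_n,v_n}]\to\mathbb E[YW_k^{\beta,v}]=\mathbb E[YW_\infty^{\beta,v}].$$
So $1+W_n^{\beta_n,v_n}\to1+W_\infty^{\beta,v}$ weakly in $L^p$, and the norms converge. Since $L^p$ is uniformly convex, the convergence is strong. This is (8), and Proposition 7 concludes. ∎

*Proof of the upper bound in Theorem 3(b).* Corollary 10 implies $p^*(\beta_c,0)=p_c$, so (16) applies at $(\beta_c,0)$. Fix $p\in(1,p_c)$. Take $n=\lfloor\exp(c'u^{-2/(d+6)})\rfloor$, with $c'$ so small that (16) covers $(\beta_c+u,0)$. By (F3) and submultiplicativity,
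$$\mathfrak f(\beta_c+u)^2\le\frac Cn\log\mathbb E[(W_n^{\beta_c+u})^p]\le\frac{C\log\log n}n ,$$
which gives the bound. ∎

## 8. Beyond the critical window

In this section $v=0$ and $\beta_c<\infty$.

**Proposition 12.** For small $u>0$ there is an integer $n_0\le\exp(Cu^{-7/2})$ such that, for all $n$,
$$\mathbb E\big[(W_n^{\beta_c+u})^{1/2}\big]\le e^{-\lfloor n/n_0\rfloor}.$$

This completes the proof of Theorem 3. Jensen's inequality gives $\mathfrak f(\beta_c+u)\le-2/n_0$, which is the lower bound in (b). For $u=(\log n)^{-1/4}$ we have $n_0=n^{o(1)}$. Since $B_n(x_n)\le Cn^{d/2}W_n$ when $|x_n|=O(\sqrt n)$, part (a) follows.

*Proof.* Let $\eta=c_0u$ be given by Lemma 8 at $\beta_c$. Take $u$ so small that $p_c+2\eta\le2$, and put
$$q=p_c+\eta,\qquad\Lambda=\lceil\exp(\eta^{-5/4})\rceil .$$
In Steps 1–3 we work at $\beta_c$. Constants do not depend on $u$.

**Step 1: a large moment.** Condition (12) fails for every $k$. Otherwise it would also hold at some $\beta>\beta_c$, and would give weak disorder there. We have $\xi_q=d\eta/(2q)\ge\eta/2$. So $(2\|W_\Lambda\|_q)^A\ge c\eta\Lambda^{\eta/2}$, and therefore
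$$\mathbb E[W_\Lambda^q]\ge\exp(c\eta^{-1/4}). \tag{17}$$

**Step 2: localization.** Let $Z^*=\max_{0\le k\le\Lambda,\,x}Z_k(x)\ge1$. We claim that
$$\mathbb E[W_\Lambda^q]\le C\,\mathbb E[(Z^*)^q]. \tag{18}$$
Let $(\mathcal W_i)$ be the site-by-site Doob martingale of $W_\Lambda$, and let $\mathcal W^*$ be its maximum. Its increments are bounded by $Z^*$. While time $k$ is being revealed,
$$\mathcal W_i=\sum_ya_y,\qquad W_\Lambda=\sum_ya_yU_y .$$
If $(k,y)$ has been revealed, then $a_y=Z_k(y)$ and $U_y=\sum_xZ_{k,\Lambda}(y,x)$. Otherwise $a_y=Z_k^\circ(y)$, and $U_y$ has the extra factor $\zeta_{k,y}$. In both cases $a_y\le Z^*$. The $U_y$ have mean one and depend only on unrevealed sites.

Suppose that $\sum a_y\le2t$ and $\max a_y\le\delta t$. Truncate each $U_y$ at time $\Lambda\wedge(k+j)$. This costs at most $\|W_\infty-W_j\|_1$ in $L^1$. The truncated variables have variance at most $C_j$ and are independent at distance greater than $2j$. So, conditionally on the revealed sites,
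$$\mathbb E|W_\Lambda-\mathcal W_i|\le2t\|W_\infty-W_j\|_1+C_j'\sqrt\delta\,t\le t/18 .$$
Here we first fix $j$ large, using weak disorder at $\beta_c$, and then fix $\delta\in(0,1)$ small.

Stop at the first $i$ with $\mathcal W_i>t$. The two conditions on $(a_y)$ are measurable at that moment, and they hold on $\{Z^*\le\delta t\}$. Doob's inequality after the stopping time gives
$$\mathbb P(\mathcal W^*>3t)\le\tfrac1{18}\mathbb P(\mathcal W^*>t)+\mathbb P(Z^*>\delta t).$$
Integrating against $qt^{q-1}dt$ and using $3^{-q}\ge1/9$ proves (18).

**Step 3: exponential growth.** There is $t\ge1$ with $\mathbb P(Z^*>t)\ge2t^{-q-\eta}$. Otherwise $\mathbb E[(Z^*)^q]\le1+4/\eta$, which contradicts (17) and (18) for small $u$.

At the first time $k$ at which some $Z_k(x)$ exceeds $t$, restart the polymer from such a site. Repeat this $\Lambda$ times. The strong Markov property gives
$$\mathbb P\Big(\max_{k\le\Lambda^2}W_k>t^\Lambda\Big)\ge(2t^{-q-\eta})^\Lambda .$$
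By Doob's inequality, $\mathbb E[W_{\Lambda^2}^{q+\eta}]\ge2^\Lambda$. Lemma 8 now gives
$$\|W_{\Lambda^2}^{\beta_c+u}\|_{p_c-\eta}\ge2^{\Lambda/2}\ge\Lambda^4 . \tag{19}$$
From now on we work at $\beta_c+u$.

**Step 4: a tail bound at a controlled height.** For $p\in[p_c-\eta,p_c]$ let $s(p)=\min\{s:\|W_s\|_p\ge\Lambda^4\}$. This function is nonincreasing, and by (19) it takes values in $[1,\Lambda^2]$. Cut the interval into pieces of length $\varepsilon=\eta/\lceil2\log_2\Lambda\rceil$. For some piece $[p,p+\varepsilon]$ we have $s:=s(p)\le2s(p+\varepsilon)$.

Submultiplicativity and the minimality of $s(p+\varepsilon)$ give $\|W_s\|_{p+\varepsilon}\le(C\Lambda^4)^2$. Hence $\mathbb E[W_s^{p+\varepsilon}]\le\Lambda^{17}$. Put $t_0=\Lambda^{17/\varepsilon}$, so that $\log t_0\le C\eta^{-7/2}$ and $\mathbb E[W_s^p;W_s>t_0]\le1$. Then
$$\Lambda^4\le\mathbb E[W_s^p]\le2+2\int_1^{t_0}t^{p_c}\,\mathbb P(W_s>t)\,\frac{dt}t .$$
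Since $\log t_0=o(\Lambda)$, there is $t\in[1,t_0]$ such that
$$\alpha:=\mathbb P(W_s>t)\ge\Lambda^3t^{-p_c}. \tag{20}$$

**Step 5: change of measure.** Markov's inequality and (20) give $1/t_0\le\alpha t\le1$. Set
$$L=\lceil\eta^{-4}\rceil,\qquad J=\lceil2L/(\alpha t)\rceil,\qquad n_0=Js .$$
Then $\log n_0\le C\eta^{-7/2}$.

Call $i\in\{0,\dots,J-1\}$ *marked* if $\sum_xZ_{is,(i+1)s}(y,x)>t$ for some $y$ with $|y|_\infty\le L\sqrt{n_0}$. Let $\mathcal E$ be the event that at least $L$ indices are marked. Marks are independent. By (20) and $s\le\Lambda^2$, their expected number is at most
$$J(3L\sqrt{n_0})^d\alpha\le CL^{1+3d/2}\Big(\frac s{\alpha t^{p_c}}\Big)^{d/2}\le CL^{1+3d/2}\Lambda^{-d/2}\le e^{-1}.$$
A union bound over $L$-tuples gives $\mathbb P(\mathcal E)\le e^{-L}$.

Now consider the probability measure $\prod_{k\le n_0}\zeta_{k,X_k}\,dP_0\,d\mathbb P$. Its marginals are $P_0$ and $W_{n_0}d\mathbb P$. Its density factorizes over blocks of length $s$. So, by translation invariance, the events
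$$\Big\{\sum_xZ_{is,(i+1)s}(X_{is},x)>t\Big\},\qquad0\le i<J,$$
are independent under this measure, each with probability $\mathbb E[W_s;W_s>t]\ge\alpha t$. Since $J\alpha t\ge2L$, Chernoff's bound shows that fewer than $L$ of them occur with probability at most $e^{-L/4}$. The walk leaves $\{|y|_\infty\le L\sqrt{n_0}\}$ by time $n_0$ with probability at most $2de^{-L^2/2}$. Hence $\mathbb E[W_{n_0};\mathcal E^c]\le Ce^{-L/4}$.

By the Cauchy–Schwarz inequality, and because $\log n_0=o(L)$,
$$\mathbb E[W_{n_0}^{1/2}]\le\mathbb P(\mathcal E)^{1/2}+\mathbb E[W_{n_0};\mathcal E^c]^{1/2}\le Ce^{-L/8}\le e^{-1}(2n_0+1)^{-d}.$$
Finally, as in [CV], decompose according to the positions at times $n_0,2n_0,\dots$, and use subadditivity of the square root:
$$\mathbb E[W_{jn_0}^{1/2}]\le\Big(\sum_x\mathbb E[Z_{n_0}(x)^{1/2}]\Big)^j\le\big((2n_0+1)^d\,\mathbb E[W_{n_0}^{1/2}]\big)^j\le e^{-j}.$$
Since $\mathbb E[W_n^{1/2}]$ is nonincreasing in $n$, the proposition follows. ∎
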